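\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\MM}{\mathfrak M}
\DeclareMathOperator{\den}{den}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Near-optimal bounds for simultaneous polynomial recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Khintchine's theorem, popular differences, polynomial recurrence}

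\begin{abstract}
Let $P_1,\dots,P_\ell$ be integer polynomials that vanish at the origin. We show that for every $A\subseteq[1,N]$ there is an $n\geq1$ such that each of the sets $A\cap(A+P_i(n))$ has density at least $(|A|/N)^2-O((\log\log N)^5/\log N)$. The error term is best possible up to a power of $\log\log N$. The previous bound, due to Lyall and Magyar, was of tower type and required the polynomials to have equal degrees. The proof lifts the problem to the moment curve and then runs an increment argument on spectral measures.
\end{abstract}
\maketitle

\setlength{\parskip}{3pt}

\section{Introduction}

\subsection{Background}
Khintchine's recurrence theorem says that a set of density $\alpha$ meets some of its translates in density at least $\alpha^2-\eps$, which is essentially what a random set achieves. Furstenberg \cite{F} showed that the translation can be taken to be a perfect square, or a value of any integer polynomial without constant term. A finite version with an explicit bound is the following.

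\begin{thmA}[Lyall and Magyar \cite{LMopt}]
Let $P\in\Z[n]$ with $P(0)=0$, and let $0<\eps\leq1/2$. If $N\geq\exp\exp(C_P\,\eps^{-1}\log\eps^{-1})$ and $A\subseteq[1,N]$, then for some $n\in\N$
\[\frac{|A\cap(A+P(n))|}{N}>\Bigl(\frac{|A|}{N}\Bigr)^2-\eps.\]
\end{thmA}

\emph{Notation:} We write $\N=\{1,2,\dots\}$, $[1,L]=\{n\in\N:n\leq L\}$ and $e(x)=e^{2\pi ix}$. The distance from $x$ to the nearest integer is $\|x\|$. All measures are finite and positive.

For certain polynomials more is known. The cosine polynomials of Slijep\v{c}evi\'c \cite{S} and of Nin\v{c}evi\'c and Slijep\v{c}evi\'c \cite{NS} allow one to take $\eps$ of order $(\log N)^{-1/3}$ for the squares, and of order $(\log N)^{-1/k}$ for an odd polynomial of degree $k$.

All of these results are proved by averaging over $n$. The problem becomes much harder when a single $n$ has to serve several polynomials, since an average may be large while at every $n$ one of the intersections is small.

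\begin{thmB}[Lyall and Magyar \cite{LMsim}]
Let $P_1,\dots,P_\ell\in\Z[n]$ with $P_i(0)=0$, and let $\eps>0$. There is an $N_0(\eps)$, depending also on the polynomials, such that whenever $N\geq N_0(\eps)$ and $A\subseteq[1,N]$, some $n\in\N$ satisfies
\begin{equation}\label{goal}
\frac{|A\cap(A+P_i(n))|}{N}>\Bigl(\frac{|A|}{N}\Bigr)^2-\eps\qquad\text{for all }1\leq i\leq\ell.
\end{equation}
If the $P_i$ all have the same degree, then $N_0(\eps)$ is at most a tower of twos of height $O(\eps^{-2})$.
\end{thmB}

Two problems are left open in \cite{LMsim}. One is the true size of $N_0(\eps)$, which the authors expected to be far below their bound, though at least exponential. The other is to obtain any bound when the degrees differ, even for the pair $n,n^2$.

There has been related progress. Chapman \cite{Ch} and Farhangi and Rodr\'iguez Mart\'in \cite{FR} proved that sets of nice recurrence are partition regular, which is a qualitative principle of the same simultaneous kind. Conlon, Dong and Hong \cite{CDH} extended Theorem B to multiple intersections in $\mathbb F_p$. Shao and Wang \cite{SW} found effective popular differences for a whole progression $x,x+P_1(n),\dots,x+P_\ell(n)$ with distinct degrees, a conclusion that does not imply \eqref{goal}. If one asks only that $A\cap(A+n^2)$ be non-empty, there is the quasi-polynomial density bound of Green and Sawhney \cite{GS}, and a power saving has been announced in \cite{OAI}.

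In this paper we answer both questions from \cite{LMsim}.

\subsection{Statement of Main Results}
Fix $k\geq2$. For $\ell\in\N$ and $0<\eps\leq1/2$ put
\[\Gamma=\exp\bigl(C\eps^{-1}\ell^5\log^5(\ell/\eps)\bigr),\]
where $C=C(k)$ is a sufficiently large constant.

\begin{thm}\label{main}
Let $P_1,\dots,P_\ell\in\Z[n]$ have degree at most $k$, zero constant term, and coefficients of absolute value at most $V\geq1$. If $N\geq V\Gamma$ and $A\subseteq[1,N]$, then \eqref{goal} holds for some $n\in\N$.
\end{thm}

For a fixed family, then, \eqref{goal} holds with $\eps=O((\log\log N)^5/\log N)$. No assumption is made on the degrees or on linear independence. The bound improves on the results quoted above even when $\ell=1$, and $\ell$ is allowed to grow like a power of $\log N$. The proof also counts return times, uniformly over all systems.

\begin{cor}\label{erg}
Let $P_1,\dots,P_\ell\in\Z[n]$ have degree at most $k$ and zero constant term. Let $T$ be an invertible measure preserving transformation of a probability space $(X,\mu)$, and let $A\subseteq X$ be measurable. For every $L\geq\Gamma$, at least $L/\Gamma$ integers $n\in[1,L]$ satisfy
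\[\mu(A\cap T^{-P_i(n)}A)\geq\mu(A)^2-\eps\qquad\text{for all }1\leq i\leq\ell.\]
\end{cor}

In general only the logarithmic factors in $\log\Gamma$ can be improved, as far as the dependence on $\eps$ is concerned.

\begin{thm}\label{lower}
There is an absolute constant $c>0$ such that, for every large $N$, some $A\subseteq[1,N]$ satisfies
\[\frac{|A\cap(A+n^2)|}{N}\leq\Bigl(\frac{|A|}{N}\Bigr)^2-\frac{c}{\log N\log\log N}\qquad\text{for all }n\in\N.\]
\end{thm}

Thus for every family that contains $n^2$, the least admissible threshold in Theorem B is
\[N_0(\eps)=\exp\bigl(\eps^{-1+o(1)}\bigr).\]
The obstruction behind Theorem \ref{lower} is of a known kind: a barrier of $1/\log N$ for cosine polynomials with nonnegative coefficients and odd power frequencies appears in \cite{NS}. We need only realize such an obstruction by a set.

Our plan of proof is taken from the paper of Lyall and Magyar on difference sets \cite{LM}. There an arbitrary family is \emph{lifted} to the single curve
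\[\gamma(n)=(n,n^2,\dots,n^k).\]
This curve is preserved by a group of dilations, which makes it possible to iterate an $L^2$ increment argument in the style of \cite{HB,Sz}. We lift spectral measures in place of sets, and the difficulty with unequal degrees then disappears. For a measure $\sigma$ on $\T^k$ write
\[f_\sigma(n)=\int_{\T^k}e(\xi\cdot\gamma(n))\,d\sigma(\xi).\]

\begin{thm}\label{lifted}
Let $\sigma_1,\dots,\sigma_\ell$ be measures on $\T^k$, each of mass at most $1$. For every $L\geq\Gamma$, at least $L/\Gamma$ integers $n\in[1,L]$ satisfy
\begin{equation}\label{good}
\Re f_{\sigma_i}(n)\geq-\eps\qquad\text{for all }1\leq i\leq\ell.
\end{equation}
\end{thm}

Three further ingredients lead to the exponent $1$ of $\eps^{-1}$. First, the increments are multiplicative, so the number of steps is logarithmic in $\eps^{-1}$. Second, an increment of size $\delta$ uses only $O(1/\delta)$ new frequencies and primes (Lemma \ref{inc}). Third, we control a polynomial Bohr set of rank $M$ at a cost whose exponent is almost linear in $M$ (Lemma \ref{prog}). For the existence of points in such sets, the method of Schmidt and of Green and Tao \cite{GT} gives an exponent of order $M^2$. Maynard \cite{M} obtained order $M$, with constants depending on $M$. We need uniformity in $M$ together with Fourier estimates, so we give a separate argument. It shares with \cite{M,BM} the principle that fractions with unrelated denominators have many distinct sums.

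\emph{Further notational convention:} From now on $c$ and $C$ denote small and large positive constants that depend only on $k$ and need not be the same at each occurrence. We fix $\tau=1/(100k)$.

\section{Reduction to a dichotomy for spectral measures}

\subsection{Proof that Theorem \ref{lifted} implies Theorem \ref{main} and Corollary \ref{erg}}
Write $P_i(n)=c_{i1}n+\dots+c_{ik}n^k$, and define $\pi_i:\T\to\T^k$ by $\pi_i(\theta)=(c_{i1}\theta,\dots,c_{ik}\theta)$. If $\sigma_i$ is the image under $\pi_i$ of a measure $\sigma$ on $\T$, then
\[f_{\sigma_i}(n)=\int_\T e(\theta P_i(n))\,d\sigma(\theta).\]
Corollary \ref{erg} follows on taking $\sigma$ to be the spectral measure of $1_A-\mu(A)$.

For Theorem \ref{main}, let $\sigma$ give mass $|N^{-1}\sum_{x\in A}e(rx/N)|^2$ to the point $r/N$, for $1\leq r<N$. The total mass is at most $1$, and
\[\Bigl(\frac{|A|}{N}\Bigr)^2+\int_\T e(\theta d)\,d\sigma(\theta)=\frac{|\{(x,y)\in A^2:x-y\equiv d \!\!\pmod N\}|}{N}\leq\frac{|A\cap(A+d)|+|d|}{N}.\]
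Apply Theorem \ref{lifted} with $\eps/3$ in place of $\eps$, and let $\Gamma_0$ be the corresponding value of $\Gamma$. We obtain $n\leq\Gamma_0$ with $f_{\sigma_i}(n)\geq-\eps/3$ for all $i$. After enlarging the constant in $\Gamma$ we have $|P_i(n)|\leq kV\Gamma_0^k\leq\eps N/3$, and \eqref{goal} follows. \qed

\subsection{Dichotomy between recurrence and spectral concentration}
For $\xi\in\T^k$, real $L>0$ and $q\in\N$, put
\[\|\xi\|_L=\max_{1\leq j\leq k}L^j\|\xi_j\|,\qquad D_q\xi=(q\xi_1,q^2\xi_2,\dots,q^k\xi_k).\]
The function $\|\cdot\|_L$ is subadditive, and we use it to measure distances in $\T^k$. We have $\xi\cdot\gamma(qn)=D_q\xi\cdot\gamma(n)$, and
\begin{equation}\label{scale}
\|\xi\cdot\gamma(n)\|\leq\frac{kn}{L}\|\xi\|_L\quad(n\in[1,L]),\qquad
\|D_q\xi\|_{L'}\leq\frac{qL'}{L}\|\xi\|_L\quad(L'\leq L/q).
\end{equation}

Given $\Theta=(\theta_1,\dots,\theta_M)\in(\T^k)^M$ and $h\in\Z^M$, write $h\cdot\Theta=\sum_m h_m\theta_m$. Let $\cB(H)=\Z^M\cap[-H,H]^M$. The sets on which we accumulate spectral mass are
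\[\cS(\Theta,H,L)=\{\xi\in\T^k:\|\xi-h\cdot\Theta\|_L\leq1\text{ for some }h\in\cB(H)\}.\]

\begin{propn}\label{key}
Let $\sigma_1,\dots,\sigma_\ell$ be measures on $\T^k$ of mass at most $1$. Let $\Theta\in(\T^k)^M$ with $M\geq C\ell/\eps$, and suppose that
\[M\leq H\leq e^M,\qquad L_0\geq\Delta:=H^{CM\log^2M}.\]
Put $\cS=\cS(\Theta,H,L_0)$ and $\delta_i=\eps+\sigma_i(\cS)$. Then one of the following holds.
\begin{itemize}
\item[(a)] At least $L_0/\Delta$ integers $n\in[1,L_0]$ satisfy \eqref{good}.
\item[(b)] There are an index $i$, an integer $Q\geq1$, a scale $L'\in[L_0/\Delta,L_0/Q]$, and $\Theta'\in(\T^k)^{M'}$ with $M\leq M'\leq M+C\sqrt\ell/\delta_i$, such that the set $\cS'=\cS(\Theta',M^5H,L')$ satisfies
\[D_Q\cS\subseteq\cS'\qquad\text{and}\qquad\sigma_i(D_Q^{-1}\cS')\geq\sigma_i(\cS)+c\,\delta_i/\sqrt\ell.\]
\end{itemize}
\end{propn}

\subsection{Proof that Proposition \ref{key} implies Theorem \ref{lifted}}
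Let $M_0=\lceil C_1\ell^2/\eps\rceil$, where $C_1=C_1(k)$ is large compared with the constants in the proposition. Begin with $\Theta$ equal to $M_0$ copies of $0$, with $H=2M_0$ and with $L_0=L$. Each time (b) occurs, replace every $\sigma_j$ by its image under $D_Q$, and replace $(\Theta,H,L_0)$ by $(\Theta',M^5H,L')$. This changes $f_{\sigma_j}(n)$ into $f_{\sigma_j}(Qn)$.

In such a step no $\delta_j$ decreases, and $\delta_i$ is multiplied by at least $1+c/\sqrt\ell$. Since $\eps\leq\delta_j\leq3/2$ throughout, the number of steps is at most
\[T_0=C\ell^{3/2}\log(2/\eps).\]
The number of frequencies added during all of these steps is at most
\[\ell\sum_{j\geq0}\frac{C\sqrt\ell}{\eps(1+c/\sqrt\ell)^j}\leq\frac{C\ell^2}{\eps}\leq M_0.\]
So at every stage $M\leq2M_0\leq H\leq(2M_0)^{5T_0+1}$. As $T_0\leq CM_0^{3/4}$, we also have $H\leq e^{M_0}$. The conditions on $M$ and $H$ therefore persist, and every value of $\Delta$ that occurs is at most $\Delta_*=\exp(CM_0T_0\log^3M_0)$. Now
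\[\log\Delta_*^{T_0+1}\leq CM_0T_0^2\log^3M_0\leq C\eps^{-1}\ell^5\log^5(\ell/\eps),\]
so we may assume that $\Gamma\geq\Delta_*^{T_0+1}$. The condition on $L_0$ then persists too, and the process ends with (a).

At that point we have at least $L/\Gamma$ solutions of \eqref{good} for the current measures. Multiplying them by the product of the moduli $Q$ gives solutions in $[1,L]$ for the original measures. \qed

\section{Preparations for the proof of Proposition \ref{key}}

In this section and the next we keep the hypotheses of Proposition \ref{key}. In particular $M$ is large in terms of $k$.

\subsection{Weyl sums}
For a rational point $a\in\T^k$, let $\den(a)$ be its order. Let $\cR_q$ be the group of points whose order divides $q$. The map $D_q$ vanishes on $\cR_q$, and for $L\geq1$ distinct points of $\cR_q$ are at distance at least $L/q$. Given $L$, define
\[S_L(\xi)=\frac1{\lfloor L\rfloor}\sum_{n\in[1,L]}e(\xi\cdot\gamma(n)),\qquad
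\MM(X)=\{a+\beta:\den(a)\leq X,\ \|\beta\|_L\leq X\}.\]
For primes $p$ put $g_p=\min(1,kp^{-1/2})$, and let $g(a)=\prod_{p\mid\den(a)}g_p$.

\begin{lem}\label{weyl}
Let $X\geq2$ and $L\geq X^C$.
\begin{itemize}
\item[(i)] If $\xi\notin\MM(X)$, then $|S_L(\xi)|\leq CX^{-1/k}$.
\item[(ii)] If $\xi=a+\beta$ with $\den(a)\leq X$ and $\|\beta\|_L\leq X$, then $|S_L(\xi)|\leq g(a)+CX^2/L$.
\end{itemize}
\end{lem}

These estimates are standard; see Appendix \ref{app}.

\subsection{A progression with few major frequencies}
By a \emph{box} we mean a set of the form $\{\xi:\|\xi-\zeta\|_L\leq\tau\}$. The next lemma is proved in Section \ref{count}.

\begin{lem}\label{prog}
Let $M\geq C$, $\Theta\in(\T^k)^M$ and $M\leq J\leq e^{3M}$. Put
\[u=\lceil40k\log M\rceil,\qquad\Delta_1=J^{1000u^2M},\]
and let $L_1\geq\Delta_1^2$. Then there are $q\in\N$ and $L\in[L_1/\Delta_1,L_1/q]$ such that the set $\Xi=\{D_q(h\cdot\Theta):h\in\cB(J)\}$ has the following properties.
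\begin{itemize}
\item[(i)] Every $\xi\in\Xi\cap\MM(M^{20k})$ satisfies $\|\xi\|_L\leq\tau$.
\item[(ii)] For $1\leq X\leq J^{5kM}$, the set $\Xi\cap\MM(X)$ is covered by at most $X^{1/(4k)}$ boxes.
\end{itemize}
\end{lem}

We apply this with
\[H_1=M^4H,\qquad J=4H_1,\qquad L_1=\tau L_0,\]
and we fix the resulting $q$ and $L$. Since $J\leq H^6$, the hypotheses hold and $L\geq\Delta_1$. Write $\xi_h=D_q(h\cdot\Theta)$ and $X_0=M^{5k}$.

\subsection{The rational part of a frequency}
Define
\begin{align*}
E&=\{\xi_h+a+\beta:h\in\cB(H_1),\ \den(a)\leq X_0,\ \|\beta\|_L\leq X_0\},\\
E^*&=\{\xi_h+a+\beta:h\in\cB(2H_1),\ \den(a)\leq X_0^2,\ \|\beta\|_L\leq2X_0\}.
\end{align*}
A point $\zeta\in E^*$ determines its rational part $a$. Indeed, two representations of $\zeta$ give $\xi_{h-h'}\in\Xi\cap\MM(X_0^4)$, so $\|\xi_{h-h'}\|_L\leq\tau$ by Lemma \ref{prog}(i). Then $\|a-a'\|_L\leq4X_0+\tau<L/X_0^4$, which forces $a=a'$.

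We denote the rational part by $a(\zeta)$. The set $E$ is symmetric. If $\zeta,\zeta'\in E$, then $\zeta-\zeta'\in E^*$ and $a(\zeta-\zeta')=a(\zeta)-a(\zeta')$. Put
\[\kappa(\zeta)=g(a(\zeta))\quad(\zeta\in E),\qquad\kappa(\zeta)=0\quad(\zeta\notin E).\]

\subsection{A weight adapted to the Bohr set}
Let $K=\lceil100MH\rceil$ and $s=10M^2$. Let $\psi(x)$ be the constant multiple of $|\sum_{r=1}^Ke(rx)|^{2s}$ that has mean $1$ on $\T$. It has degree less than $sK\leq H_1$, and its Fourier coefficients lie in $[0,1]$. Hence $0\leq\psi\leq\psi(0)\leq3H_1\leq H^6$. Since $|\sum_{r=1}^Ke(rx)|\leq1/(2\|x\|)$, we also have
\begin{equation}\label{tail}
\psi(x)\leq4^{-s}H^6\qquad\text{when }\|x\|\geq1/K.
\end{equation}
For $x\in\Z^k$ set
\[W(x)=\prod_{m=1}^M\psi(D_q\theta_m\cdot x)=\sum_{h\in\cB(H_1)}b_h\,e(\xi_h\cdot x).\]
Here $W\geq0$, $0\leq b_h\leq1$ and $b_0=1$. Let $\nu$ be the probability measure on $[1,L]$ proportional to $W(\gamma(n))$; the proof of Lemma \ref{meas} shows that this weight is not identically zero. Put
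\[\widehat\nu(\zeta)=\sum_n\nu(n)e(\zeta\cdot\gamma(n)),\qquad
\Omega=\{n\in[1,L]:\|\theta_m\cdot\gamma(qn)\|\leq1/K\text{ for all }m\}.\]

\section{The proof of Proposition \ref{key}}

The proposition follows from two lemmas. The first says that $\nu$ is concentrated on $\Omega$ and that, up to translation by the points $\xi_h$, its Fourier transform is no larger than an ordinary Weyl sum is allowed to be.

\begin{lem}\label{meas}
We have $\nu(\Omega)\geq3/4$ and $\nu(n)\leq4H^{6M}/L$ for all $n$. Moreover
\[|\widehat\nu(\zeta)|\leq2^{k+1}\kappa(\zeta)+CM^{-5/2}\qquad\text{for all }\zeta\in\T^k.\]
\end{lem}

The second is the $L^2$ increment. For a set $\cP$ of primes, let $E^*(\cP)$ be the set of $\zeta\in E^*$ such that every prime factor of $\den(a(\zeta))$ lies in $\cP$.

\begin{lem}\label{inc}
Let $1/M\leq\delta\leq1$, and let $\sigma$ be a measure on $\T^k$ of mass at most $1$ with $\sum_n\nu(n)|f_\sigma(n)|^2\geq\delta^2$. Then there are $\vartheta_1,\dots,\vartheta_r\in\T^k$ and a set $\cP^*$ of primes, with $r,|\cP^*|\leq C/\delta$, such that
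\[\sigma\Bigl(\bigcup_{j\leq r}\bigl(\vartheta_j+E^*(\cP^*)\bigr)\Bigr)\geq c\delta.\]
\end{lem}

Let us deduce the proposition. Let $\rho_i$ be the image under $D_q$ of the restriction of $\sigma_i$ to $\T^k\setminus\cS$. If $n\in\Omega$, then $qn\leq\tau L_0$. By \eqref{scale}, every $\xi\in\cS$ then satisfies $\|\xi\cdot\gamma(qn)\|\leq MH/K+k\tau\leq1/50$. Consequently
\begin{equation}\label{split}
\Re f_{\sigma_i}(qn)\geq\tfrac12\sigma_i(\cS)-|f_{\rho_i}(n)|\qquad(n\in\Omega).
\end{equation}

Suppose first that $\sum_n\nu(n)|f_{\rho_i}(n)|^2<\delta_i^2/(16\ell)$ for every $i$. By Chebyshev's inequality and Lemma \ref{meas}, the set of $n\in\Omega$ with $|f_{\rho_i}(n)|\leq\delta_i/2$ for all $i$ has $\nu$-measure at least $1/2$. It therefore has at least $L/(8H^{6M})\geq L_0/\Delta$ elements. For each of them \eqref{split} gives $\Re f_{\sigma_i}(qn)\geq-\eps/2$ for all $i$. This is (a).

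Otherwise Lemma \ref{inc} applies to some $\rho_i$, with $\delta=\delta_i/(4\sqrt\ell)\geq1/M$. Let $q'$ be the product, over $p\in\cP^*$, of the largest power of $p$ not exceeding $X_0^2$. Then $q'\leq M^{CM}$, and $D_{q'}a(\zeta)=0$ for all $\zeta\in E^*(\cP^*)$. Put
\[Q=qq',\qquad L'=\frac{L}{2X_0q'},\qquad\Theta'=(D_Q\theta_1,\dots,D_Q\theta_M,D_{q'}\vartheta_1,\dots,D_{q'}\vartheta_r).\]
We have $L_0/\Delta\leq L'\leq L_0/Q$ and $2H_1\leq M^5H$. By \eqref{scale}, the set $\cS'$ contains $D_Q\cS$ and each of the sets $D_{q'}(\vartheta_j+E^*(\cP^*))$. Since $\rho_i$ comes from the part of $\sigma_i$ outside $\cS$, it follows that $\sigma_i(D_Q^{-1}\cS')\geq\sigma_i(\cS)+c\delta$. This is (b). \qed

\subsection{Proof of Lemma \ref{meas}}
Throughout, $h$ ranges over $\cB(H_1)$. Let $Z$ be the sum of $b_h$ over those $h$ with $\|\xi_h\|_L\leq\tau$, so that $Z\geq1$.

\begin{claim}\label{cbox}
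For any box, the sum of $b_h$ over those $h$ for which $\xi_h$ lies in the box is at most $2^kZ$.
\end{claim}

\begin{proof}
The function $\phi(\beta)=\prod_j\max(0,1-L^j\|\beta_j\|/(2\tau))$ has nonnegative and summable Fourier coefficients. Since $W\geq0$, for every $\zeta$ we have
\[\sum_hb_h\phi(\xi_h-\zeta)=\sum_{x\in\Z^k}\widehat\phi(x)W(x)e(-\zeta\cdot x)\leq\sum_{x\in\Z^k}\widehat\phi(x)W(x)=\sum_hb_h\phi(\xi_h).\]
If $\phi(\xi_h)\neq0$, then $\|\xi_h\|_L\leq\tau$ by Lemma \ref{prog}(i). So the last sum is at most $Z$. Finally, $\phi(\xi-\zeta)\geq2^{-k}$ on the box centred at $\zeta$.
\end{proof}

Fix $\zeta$, and let $I(X)=\{h:\xi_h+\zeta\in\MM(X)\}$ for $X\geq2$. If $h,h'\in I(X)$, then $\xi_h-\xi_{h'}\in\Xi\cap\MM(X^2)$. Fixing $h'$ and using Lemma \ref{prog} and Claim \ref{cbox}, we get
\begin{equation}\label{weights}
\sum_{h\in I(X_0)}b_h\leq2^kZ,\qquad\sum_{h\in I(X)}b_h\leq2^kX^{1/(2k)}Z\quad(2\leq X\leq2J^{2kM}).
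\end{equation}
Split the remaining $h$ among the sets $I(2X)\setminus I(X)$, with $X=2^jX_0\leq J^{2kM}$. Any $h$ still left lies outside $I(J^{2kM})$, and there are at most $J^M$ of these. Lemma \ref{weyl}(i) now gives
\begin{equation}\label{minor}
\sum_{h\notin I(X_0)}b_h|S_L(\xi_h+\zeta)|\leq CZ\sum_{j\geq0}(2^jX_0)^{-1/(2k)}+CJ^MJ^{-2M}\leq CM^{-5/2}Z.
\end{equation}

Take $\zeta=0$ first. Then $I(X_0)$ consists exactly of the $h$ with $\|\xi_h\|_L\leq\tau$, and for these $\Re S_L(\xi_h)\geq0.9$ by \eqref{scale}. Hence the mean of $W(\gamma(n))$ over $[1,L]$ is
\[Z'=\sum_hb_hS_L(\xi_h)\geq Z/2\geq1/2.\]
The bound for $\nu(n)$ follows because $W\leq H^{6M}$. By \eqref{tail} and the assumption $H\leq e^M$, the complement of $\Omega$ has $\nu$-measure at most $2\cdot4^{-10M^2}H^{6M}\leq1/4$.

For general $\zeta$ we have $\widehat\nu(\zeta)=\sum_hb_hS_L(\xi_h+\zeta)/Z'$. If $h\in I(X_0)$, then $\zeta\in E$ and $\xi_h+\zeta=a(\zeta)+\beta$ with $\|\beta\|_L\leq X_0$. So $|S_L(\xi_h+\zeta)|\leq\kappa(\zeta)+M^{-3}$ by Lemma \ref{weyl}(ii). Combining this with \eqref{weights} and \eqref{minor} finishes the proof. \qed

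\subsection{Proof of Lemma \ref{inc}}
Put $c_1=2^{-k-2}$. Expanding the square and using Lemma \ref{meas} and $\delta\geq1/M$, we find that
\begin{equation}\label{energy}
\iint\kappa(\theta-\theta')\,d\sigma(\theta)\,d\sigma(\theta')\geq c_1\delta^2.
\end{equation}

We first replace $\kappa$ by indicator functions, by reading $g_p$ as a probability. Similar local probabilities are used in \cite{FLMMR}. Let $Y=4k^2/(c_1\delta^2)$, and form a random set $\cP$ by including each prime $p\leq Y$ independently with probability $g_p$. For $j=0,1$, let $E_j$ be the set of $\zeta\in E$ such that $\den(a(\zeta))$ has exactly $j$ distinct prime factors outside $\cP$. For a measure $\rho$ define
\[\cE(\rho)=\iint(1_{E_0}+\delta1_{E_1})(\theta-\theta')\,d\rho(\theta)\,d\rho(\theta').\]
Note that $kY^{-1/2}\leq\delta$. Considering in turn the cases in which $\den(a(\zeta))$ has no, one, or at least two prime factors above $Y$, we see that
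\[\kappa(\zeta)\leq\mathbb P(\zeta\in E_0)+\delta\,\mathbb P(\zeta\in E_1)+k^2/Y.\]
By \eqref{energy}, the expectation of $\cE(\sigma)$ is at least $\frac34c_1\delta^2$. Also
\[\mathbb E\,2^{|\cP|}\leq\exp\Bigl(\sum_{p\leq Y}g_p\Bigr)\leq e^{C/\delta},\]
so with a larger $C$ the event $|\cP|>C/\delta$ has probability at most $c_1\delta^2/4$. Since $\cE(\sigma)\leq1$ always, we can fix $\cP$ with
\[|\cP|\leq C/\delta,\qquad\cE(\sigma)\geq c_1\delta^2/2.\]

Call a set a \emph{cell} if it has the form $\vartheta+E^*(\cP\cup\cP')$, where $\vartheta\in\T^k$ and $\cP'$ consists of at most two primes. The following claim is proved by counting paths of length two, as in the K\H{o}v\'ari--S\'os--Tur\'an theorem.

\begin{claim}\label{cell}
If $\rho$ has mass at most $1$ and every cell has $\rho$-measure at most $\omega$, then $\cE(\rho)\leq\omega+\delta\sqrt{2\omega}$.
\end{claim}

\begin{proof}
Each translate of $E_0$ lies in a cell, so $E_0$ contributes at most $\omega$. By the Cauchy--Schwarz inequality,
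\[\Bigl(\iint1_{E_1}(\theta-\theta')\,d\rho\,d\rho\Bigr)^2\leq\iint\rho\bigl((\theta'+E_1)\cap(\theta''+E_1)\bigr)\,d\rho(\theta')\,d\rho(\theta'').\]
Consider a pair $(\theta',\theta'')$ for which the intersection is non-empty. Then $\theta''-\theta'\in E^*$, and $b=a(\theta''-\theta')$ satisfies
\[b=a(\theta-\theta')-a(\theta-\theta'')\]
for every $\theta$ in the intersection. If all prime factors of $\den(b)$ lie in $\cP$, then $\theta''$ lies in the cell $\theta'+E^*(\cP)$. Such pairs contribute at most $\omega$ in total.

Otherwise, let $\cP'$ be the non-empty set of prime factors of $\den(b)$ outside $\cP$. Take $\theta$ in the intersection, and let $p'$ and $p''$ be the primes outside $\cP$ that divide $\den(a(\theta-\theta'))$ and $\den(a(\theta-\theta''))$ respectively. Then $\cP'\subseteq\{p',p''\}$. If $p'\neq p''$, both of them divide $\den(b)$. If $p'=p''$, then $\cP'=\{p'\}$. In either case $p'\in\cP'$. Thus the whole intersection lies in the cell $\theta'+E^*(\cP\cup\cP')$, and these pairs also contribute at most $\omega$.
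\end{proof}

If some cell has $\sigma$-measure greater than $\delta$, the lemma holds with $r=1$. Assume that none does. Let $U$ be a finite union of cells with $\sigma(U)\leq c_1\delta/16$, and let $\rho$ be the restriction of $\sigma$ to the complement of $U$. For each fixed $\theta'$, the integrand in $\cE$ has $\sigma$-integral at most $2\delta$. By symmetry,
\[\cE(\rho)\geq\cE(\sigma)-4\delta\,\sigma(U)\geq c_1\delta^2/4.\]
By Claim \ref{cell}, some cell has $\rho$-measure greater than $c_1^2\delta^2/128$.

Start with $U=\emptyset$ and adjoin such cells one at a time. After at most $C/\delta$ steps we have $\sigma(U)>c_1\delta/16$. It remains to let $\cP^*$ consist of $\cP$ together with the extra primes of the chosen cells. \qed

\section{The proof of Lemma \ref{prog}}\label{count}

Put $\lambda=16u^2$. We first choose $q$ and $L$ so that few points of $\Xi$ lie near any one group $\cR_{q'}$. We then show that this bounds the number of points near all of these groups taken together.

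\subsection{Choosing the progression}
By a \emph{signed sum} of a list we mean a combination with coefficients in $\{0,\pm1\}$, not all zero. A list is \emph{dissociated} if no signed sum vanishes. We use maximal dissociated lists in the manner of Chang \cite{C}.

Let $s_0=\lceil20M\log J\rceil$. A dissociated list of length $s$ in $\cB(J^3)$ has $2^s$ distinct subset sums, so $2^s\leq(2sJ^3+1)^M$. This fails for $s=s_0$, and so every such list has length less than $s_0$. Note also that $s_0\leq61M^2\leq\tau e^\lambda$.

Choose $s\geq0$ as large as possible such that there are $q\in\N$, a real $L$, and a dissociated list $h_1,\dots,h_s\in\cB(J^3)$ with
\[L_1e^{-2\lambda s}\leq L\leq L_1/q,\qquad\|D_q(h_i\cdot\Theta)\|_L\leq\tau/s_0\quad(1\leq i\leq s).\]
The value $s=0$ is admissible, with $q=1$ and $L=L_1$. Since $s<s_0$, we have $L\geq L_1/\Delta_1\geq\Delta_1$. Write $\xi_h=D_q(h\cdot\Theta)$ for $h\in\cB(J^3)$.

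\begin{claim}\label{local}
Let $q'\in\N$ and $R\geq1$. The points $\xi_h$, $h\in\cB(J^3)$, that lie within distance $R$ of $\cR_{q'}$ are covered by at most $(q'R)^{2/\lambda}$ boxes. If $q'R\leq e^\lambda$, they all satisfy $\|\xi_h\|_L\leq\tau$.
\end{claim}

\begin{proof}
Among these points take a longest list $\xi_{h_1'},\dots,\xi_{h_r'}$ all of whose signed sums have $\|\cdot\|_L>\tau$. By maximality, each of the points lies within $\tau$ of one of the at most $3^r$ combinations of the list with coefficients in $\{0,\pm1\}$. It is therefore enough to show that $q'R>e^{\lambda r}$ whenever $r\geq1$.

Suppose not. The list $h_1,\dots,h_s,h_1',\dots,h_r'$ is dissociated, because a vanishing signed sum would have to involve some $h_j'$ and would produce a signed sum of the $\xi_{h'_j}$ of size at most $s\tau/s_0\leq\tau$. Put $L'=Le^{-2\lambda r}$, so that $L'\leq L/q'$. By \eqref{scale},
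\[\|D_{q'}\xi_{h_i}\|_{L'}\leq\tau/s_0,\qquad\|D_{q'}\xi_{h_j'}\|_{L'}\leq q'Re^{-2\lambda r}\leq e^{-\lambda}\leq\tau/s_0.\]
So $s+r$ is admissible, with $qq'$ and $L'$. This contradicts the choice of $s$.
\end{proof}

If $X\leq e^{\lambda/2}$, Claim \ref{local} places all of $\Xi\cap\MM(X)$ in the box centred at $0$. This proves (i), and it proves (ii) for such $X$. From now on we assume that $e^{\lambda/2}<X\leq J^{5kM}$.

\subsection{Sums of fractions}
For a set $\cG\subseteq\T^k$, let $t\cG$ denote its $t$-fold sumset.

\begin{claim}\label{thin}
Let $\cG$ be a set of rational points of order at most $X$, and let $t\in\N$. Then
\[|\cG|\leq2X^{1/u}\,|t\cG|^{1/t}\max_{q'\leq X^{3ut}}|\cG\cap\cR_{q'}|.\]
\end{claim}

\begin{proof}
We may assume that $\cG$ is non-empty. Choose $a_1,\dots,a_t\in\cG$ independently and uniformly. For each prime power $p^j$, $j\geq1$, let $\pi(p^j)$ be the probability that $p^j\mid\den(a_1)$. Then
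\[\sum_{p^j}\pi(p^j)\log p=\mathbb E\log\den(a_1)\leq\log X.\]
Call $p^j$ \emph{popular} if $\pi(p^j)\geq1/(ut)$. Let $q_0$ be the product that has one factor $p$ for each popular $p^j$. Then $q_0\leq X^{ut}$.

Let $q_1$ be the random product that has one factor $p$ for each unpopular $p^j$ dividing at least two of the numbers $\den(a_i)$. We have
\[\mathbb E\log q_1\leq\binom t2\sum_{p^j\text{ unpopular}}\pi(p^j)^2\log p\leq\frac{t}{2u}\log X.\]
Hence at least half of all tuples have $q_1\leq X^{t/u}$.

Every $\den(a_i)$ divides $q'=q_0q_1\den(a_1+\dots+a_t)$. To see this, let $p^v$ be the highest power of a prime $p$ that divides any $\den(a_i)$. If it divides only one of them, then it divides the order of the sum. If it divides at least two, then each of $p,p^2,\dots,p^v$ contributes a factor $p$ to $q_0q_1$.

When $q_1\leq X^{t/u}$ we have $q'\leq X^{3ut}$. Count these tuples by specifying first their sum, then $q_1$, and then each $a_i\in\cG\cap\cR_{q'}$. This gives
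\[\tfrac12|\cG|^t\leq|t\cG|\,X^{t/u}\max_{q'\leq X^{3ut}}|\cG\cap\cR_{q'}|^t,\]
and the claim follows on taking $t$th roots.
\end{proof}

\subsection{Counting the major frequencies}
Let $\cF$ be the set of rational points of order at most $X$ that lie within distance $X$ of $\Xi$. Let $t_*=2^{j_*}$ be the least power of $2$, with $j_*\geq0$, such that $X^{t_*}\geq J^{4uM}$. Then $X^{t_*}\leq J^{8uM}$. Since $\log X>8u^2$ and $\log J\leq3M$, it follows that $t_*\leq M^2$ and $j_*\leq3\log M$.

Let $t\leq t_*$. As $tJ\leq J^3$, each point of $t\cF$ lies within $tX$ of some $\xi_h$ with $h\in\cB(J^3)$. If $q'\leq X^{3ut_*}$, then $q'\leq J^{24u^2M}$, and so distinct points of $\cR_{q'}$ are at distance at least $L/q'>2tX+2\tau$. For distinct points of $t\cF\cap\cR_{q'}$, the corresponding $\xi_h$ therefore cannot lie in a common box. Claim \ref{local} gives
\begin{equation}\label{H1}
|t\cF\cap\cR_{q'}|\leq(q'tX)^{2/\lambda}\qquad(t\leq t_*,\ q'\leq X^{3ut_*}).
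\end{equation}
Any two points of $t_*\cF$ lie in some $\cR_{q'}$ with $q'\leq X^{2t_*}$. Distinct points thus correspond to distinct $h$, and
\begin{equation}\label{H2}
|t_*\cF|\leq|\cB(J^3)|\leq J^{4M}\leq X^{t_*/u}.
\end{equation}

We now pass from small moduli to large ones by repeated squaring. This step was suggested by the contraction argument that Karger \cite{K} used to count small cuts in a graph. For $0\leq j\leq j_*$ define
\[N_j=\max\{|\cF\cap\cR_{q'}|:q'\leq X^{3u2^j}\}.\]
By \eqref{H1} with $t=1$ we have $N_0\leq X^{8u/\lambda}\leq X^{1/u}$.

Let $j<j_*$ and $t=2^j$, and take $\cG=\cF\cap\cR_{q'}$ with $q'\leq X^{6ut}$. Then $t\cG\subseteq t\cF\cap\cR_{q'}$ and $q'tX\leq X^{8ut}$, so \eqref{H1} gives $|t\cG|\leq X^{t/u}$. Since $X^{1/u}\geq2$, Claim \ref{thin} yields
\[N_{j+1}\leq X^{3/u}N_j.\]
In the same way, Claim \ref{thin} with $\cG=\cF$ and $t=t_*$, together with \eqref{H2}, gives $|\cF|\leq X^{3/u}N_{j_*}$. Therefore $|\cF|\leq X^{(3j_*+4)/u}$.

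Finally, for each $a\in\cF$, Claim \ref{local} covers the points of $\Xi$ within distance $X$ of $a$ by at most $X^{4/\lambda}\leq X^{1/u}$ boxes. The number of boxes needed for $\Xi\cap\MM(X)$ is thus at most
\[X^{(3j_*+5)/u}\leq X^{(9\log M+5)/(40k\log M)}\leq X^{1/(4k)}.\]
This proves Lemma \ref{prog}, and with it Theorems \ref{lifted} and \ref{main} and Corollary \ref{erg}. \qed

\section{The proof of Theorem \ref{lower}}

In this section all constants are absolute. Let $Y=C_2\log^2N$ with $C_2$ large, and let $\mathcal Q$ be the set of primes $p\equiv1\pmod4$ in $[Y,2Y]$. Then $|\mathcal Q|\geq cY/\log Y$. Let $\Lambda$ be the set of fractions $a/p$ with $p\in\mathcal Q$, $0<a<p/2$ and $a$ a quadratic non-residue modulo $p$. Give $\theta=a/p$ the weight $w_\theta=4/((p-1)|\mathcal Q|)$. These weights sum to $1$. Put
\[\rho(d)=\sum_{\theta\in\Lambda}w_\theta\cos(2\pi\theta d).\]

If $p\nmid n$, the evaluation of the quadratic Gauss sum shows that the mean of $e(an^2/p)$ over the non-residues $a$ is $-(1+\sqrt p)/(p-1)\leq-(2Y)^{-1/2}$. This mean is unchanged if we use cosines and restrict to $a<p/2$, because $-1$ is a residue. An integer $n\leq N$ has at most $\log N/\log Y$ prime factors in $\mathcal Q$. Hence, for $C_2$ large,
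\begin{equation}\label{neg}
\rho(n^2)\leq-\frac1{\sqrt{2Y}}+\frac{C\log N}{Y}\leq-\frac{c}{\log N}\qquad(1\leq n\leq N).
\end{equation}

Let $v=1/(100\log\log N)$, take independent uniform phases $\varphi_\theta\in\T$, and define
\[F(x)=\sum_{\theta\in\Lambda}\sqrt{2vw_\theta}\,\cos2\pi(\theta x+\varphi_\theta).\]
The coefficients sum to at most $Y$, and the points $0$ and $\pm\theta$, $\theta\in\Lambda$, are $1/(4Y^2)$-separated in $\T$. So for every choice of phases, every interval $I$ of integers and every $d$,
\[\sum_{x\in I}F(x)=O(Y^4),\qquad\sum_{x\in I}F(x)F(x+d)=v\rho(d)|I|+O(Y^4).\]

By Hoeffding's inequality, $|F(x)|>1$ with probability at most $2e^{-1/(4v)}=2(\log N)^{-25}$ for each $x$. Fix phases for which this happens at no more than $2N(\log N)^{-25}$ points of $[1,N]$. Let $\widetilde F$ be obtained from $F$ by replacing its values at these points by $0$. As $|F|\leq Y$, the two formulas above hold for $\widetilde F$ with error $O(N(\log N)^{-20})$, provided that $I$ and $I+d$ lie in $[1,N]$.

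Now place each $x\in[1,N]$ in $A$ independently with probability $(1+\widetilde F(x))/2$. By the bounded differences inequality there is an outcome in which $|A|$ and all of the numbers $|A\cap(A+d)|$, $1\leq d<N$, are within $N^{2/3}$ of their means. For this set,
\[\frac{|A|}N=\frac12+O((\log N)^{-20}),\qquad\frac{|A\cap(A+d)|}{N}=\Bigl(1-\frac dN\Bigr)\frac{1+v\rho(d)}4+O((\log N)^{-20}).\]
Together with \eqref{neg} this proves the theorem when $n^2<N$. When $n^2\geq N$ the intersection is empty. \qed

\appendix

\section{The proof of Lemma \ref{weyl}}\label{app}

We quote the following estimate from Appendix A of the revised version of \cite{LM}. Let $0<\eta\leq1$ and $N\in\N$. Suppose that there are no $q\leq\eta^{-k}$ and $a\in\cR_q$ with $\|\xi-a\|_N\leq\eta^{-k}$. Then $|S_N(\xi)|\leq C\eta+CN^{-c}$. Part (i) follows on taking $N=\lfloor L\rfloor$ and $\eta^{-k}=2^{-k}X$, the case $X<2^k$ being trivial.

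For (ii), put $q=\den(a)$ and $G(a)=q^{-1}\sum_{r\bmod q}e(a\cdot\gamma(r))$. Splitting the sum into residue classes modulo $q$ and comparing with an integral, as in \cite[Theorem 7.2]{V}, gives
\[S_L(a+\beta)=G(a)\,\frac1L\int_0^Le(\beta\cdot\gamma(t))\,dt+O\Bigl(\frac{q(1+\|\beta\|_L)}{L}\Bigr),\]
where $\beta$ is represented in $[-1/2,1/2]^k$. It remains to show that $|G(a)|\leq g(a)$.

By the Chinese remainder theorem we may assume that $q=p^j$. We may also assume that $p>k^2$, since otherwise $g_p=1$. Write $a\cdot\gamma(r)=\Phi(r)/p^j$ with $\Phi\in\Z[r]$. The reduction of $\Phi$ modulo $p$ has degree between $1$ and $k$. If $j=1$, Weil's bound \cite{W} gives $|G(a)|\leq(k-1)p^{-1/2}$. If $j\geq2$, averaging over the shifts $r\mapsto r+p^{j-1}y$ shows that only those $r$ with $p\mid\Phi'(r)$ contribute. These occupy at most $k-1$ classes modulo $p$, so $|G(a)|\leq(k-1)/p$. \qed

\end{document}
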